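# Minimax certification of an arbitrary quantum state

Claude

*Autonomous unpublished manuscript*

**Abstract.** State certification is the problem of deciding, from $n$ copies of an unknown quantum state $\rho$, whether $\rho$ equals a given state $\sigma$ or is far from it in trace norm. We determine the minimax separation rate for every $\sigma$, up to constants that depend only on the error probability. This is done both for collective measurements and for adaptive single-copy measurements. In the first model the rate is an explicit functional of the spectral tails of $\sigma$. In the second it is the value of a convex extreme problem, and nonadaptive measurements attain it. In each model, the earlier upper and lower bounds could differ by a power of $n$.

## 1. Introduction

Let $\sigma$ be a known quantum state on $\mathbb C^d$, $d\ge2$, that is, a positive semidefinite matrix of unit trace. Given $n$ copies of an unknown state $\rho$, we wish to test

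$$H_0:\rho=\sigma\qquad\text{versus}\qquad H_1:\|\rho-\sigma\|_1\ge r. \tag{1.1}$$

Here $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$ denote the trace, Hilbert–Schmidt and operator norms.

We work in an eigenbasis $e_1,\dots,e_d$ of $\sigma$, with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, and set $\lambda_k=0$ for $k>d$. The entries of $\rho-\sigma$ are then observed at unequal noise levels, governed by the $\lambda_k$. The spectrum of $\sigma$ thus plays a role similar to that of the singular values in an inverse problem.

For the worst $\sigma$, the required number of copies is of order $d/r^2$ with collective measurements [2, 13], and of order $d^{3/2}/r^2$ when copies are measured one at a time [3, 4]. Intermediate models are studied in [15]. For classical distributions, Valiant and Valiant [14] found the answer for each individual null hypothesis; see also [6].

The quantum version of this *instance-optimal* problem was taken up by Chen, Li and O'Donnell [5] and by Chen, Huang, Li and Liu [4] for single-copy measurements, and by O'Donnell and Wadhwa [12] for collective ones. To our knowledge, their bounds are the best available. Up to powers of $\log(d/r)$, they place the required number of copies between

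$$\Psi(\underline\sigma)/r^2\quad\text{and}\quad\Psi(\overline\sigma)/r^2. \tag{1.2}$$

Here $\Psi(\sigma)=(\operatorname{tr}\sqrt\sigma)^2$ in the collective model, and $\Psi(\sigma)=\sqrt{\operatorname{rank}\sigma}\,(\operatorname{tr}\sqrt\sigma)^2$ in the single-copy model. The state $\underline\sigma$ is obtained by deleting eigenvalues of total mass $O(r)$, while for $\overline\sigma$ only mass $O(r^2)$ is deleted. Because the truncations differ, (1.2) does not determine even the exponent of the rate for polynomially decaying spectra.

Our aim is to close these gaps for every $\sigma$ in both models. We follow the method used for ill-posed inverse problems by Ingster, Sapatinas and Suslina [8]; see also [9]. There, one convex extreme problem for the fourth powers of the signal amplitudes supplies both a random-sign prior and the weights of a $\chi^2$-test.

Section 2 sets out the minimax framework. Section 3 describes the results and compares them with (1.2). Section 4 contains the general theorems and two applications. All proofs are collected in Section 5.

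## 2. State certification: The minimax framework

A measurement is a finite family of positive semidefinite matrices $M_a$ with $\sum_aM_a=I$. Applied to $\rho$, it gives outcome $a$ with probability $\operatorname{tr}\rho M_a$. We consider two classes of tests.

(1) A *collective* test is based on an arbitrary measurement of $\rho^{\otimes n}$.

(2) A *single-copy* test measures the copies one after another. Each measurement may depend on the earlier outcomes and on an independent random seed. The test is *nonadaptive* if the measurements depend on the seed only.

Let $\gamma_n^c(r)$ and $\gamma_n^s(r)$ be the infima, over these two classes, of the sum of the type I and the maximal type II error probabilities in (1.1). They are zero when the alternative is empty. Clearly $\gamma_n^c\le\gamma_n^s$.

We call $r_n^*=r_n^*(\sigma)$ a *separation rate* for a class of tests if, for each $\delta\in(0,1/2)$, there are constants $c_\delta,C_\delta>0$, depending on $\delta$ alone, such that for all $n$, $d$ and $\sigma$,

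$$\gamma_n(r)\ge1-\delta\ \text{ if }r\le c_\delta r_n^*,\qquad \gamma_n(r)\le\delta\ \text{ if }r\ge C_\delta r_n^*. \tag{2.1}$$

A separation rate determines the required number of copies up to a constant rescaling of $r$. The classical theorem of [14] involves such a rescaling as well.

## 3. Minimax certification: A short description of the main results

Let $R_k=\sum_{l\ge k}\lambda_l$. For collective tests, the separation rate is

$$r_n^c=\min_{K\ge1}\Big\{R_{K+1}+\frac1{\sqrt n}\Big(\sum_{k\le K}k^{-1/3}R_k^{2/3}\Big)^{3/4}\Big\}. \tag{3.1}$$

For single-copy tests, it is the value of the extreme problem

$$r_n^s=\max\sum_i\Big(\lambda_i\sum_{l\ge i}\eta_{il}^2\Big)^{1/2}, \tag{3.2}$$

where the maximum is over nonnegative arrays $(\eta_{il})_{i\le l}$ such that

$$\sum_{i\le l}\eta_{il}^2\le\lambda_l\ \text{ for all }l,\qquad n^2\sum_l\max_{i\le l}\eta_{il}^4\le1. \tag{3.3}$$

In the variables $\eta_{il}^2$, this is the maximization of a concave function over a convex set.

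The number $\eta_{il}$ is the amplitude with which $e_i$ is tilted towards $e_l$. Attaching independent uniform phases to these amplitudes gives the prior. The first constraint in (3.3) keeps the perturbed matrix positive. The second corresponds to the sum of fourth powers in [8]. It contains a maximum over $i$ because a measurement of one copy must divide its information about column $l$ among the rows. The Lagrange multipliers of the problem prescribe this division and give the weights of the test.

Table 1 lists the rates for polynomial and exponential spectra. Table 2 shows what (1.2) gives for polynomial spectra when the smallest eigenvalues are the ones deleted.

**Table 1.** *Separation rates, for $d\ge n^2$*

| Spectrum | Collective | Single-copy |
|---|---|---|
| $\lambda_k\asymp k^{-1-\alpha}$, $0<\alpha<1/2$ | $n^{-\alpha/(1+\alpha)}$ | $n^{-2\alpha/(2\alpha+3)}$ |
| $\alpha=1/2$ | $n^{-1/3}$ | $n^{-1/4}(\log n)^{7/8}$ |
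| $1/2<\alpha<1$ | $n^{-\alpha/(1+\alpha)}$ | $n^{-\alpha/(2\alpha+1)}$ |
| $\alpha=1$ | $n^{-1/2}(\log n)^{3/4}$ | $n^{-1/3}$ |
| $\alpha>1$ | $n^{-1/2}$ | $n^{-\alpha/(2\alpha+1)}$ |
| $\lambda_k\asymp e^{-\beta k}$ | $n^{-1/2}$ | $n^{-1/2}(\log n)^{1/4}$ |

**Table 2.** *Earlier bounds on the rates, without logarithmic factors*

| Model | Lower bound | Upper bound |
|---|---|---|
| Collective, $\alpha<1$ | $n^{-\alpha/(1+\alpha)}$ | $n^{-\alpha/2}$ |
| Single-copy, $\alpha<1$ | $n^{-2\alpha/(2\alpha+3)}$ | $n^{-\alpha/3}$ |
| Single-copy, $\alpha>1$ | $n^{-2\alpha/(4\alpha+1)}$ | $n^{-\alpha/(2\alpha+1)}$ |

In the single-copy model with $1/2<\alpha<1$, neither side of (1.2) has the correct exponent. For example, at $\alpha=3/4$ the earlier bounds are $n^{-1/3}$ and $n^{-1/4}$, and the rate is $n^{-3/10}$.

## 4. Minimax certification: Separation rates

### 4.1. A general result for collective measurements

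**Theorem 4.1.** *For each $\delta\in(0,1/2)$ there are $c_\delta,C_\delta>0$ such that the following hold for all $n$, $d$ and $\sigma$.*

(a) *(Lower bound.) If $r\le c_\delta r_n^c$, then $\gamma_n^c(r)\ge1-\delta$.*

(b) *(Upper bound.) If $r\ge C_\delta r_n^c$, then $\gamma_n^c(r)\le\delta$.*

See Section 5.2 for the proof.

**Remark 4.1.** Part (a) uses the quantum second-moment method of [12], with a block-unitary prior of the same kind. Our contribution there is the choice of blocks and amplitudes. The statistic in (b) is a weighted sum, over nested spectral tails, of swap statistics of the kind used in [2].

### 4.2. A general result for single-copy measurements

**Theorem 4.2.** *For each $\delta\in(0,1/2)$ there are $c_\delta,C_\delta>0$ such that the following hold for all $n$, $d$ and $\sigma$.*

(a) *(Lower bound.) If $r\le c_\delta r_n^s$, then $\gamma_n^s(r)\ge1-\delta$.*

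(b) *(Upper bound.) If $r\ge C_\delta r_n^s$, then some nonadaptive single-copy test has total error probability at most $\delta$.*

See Sections 5.3–5.5 for the proof. In particular, adaptivity improves the separation rate by at most a constant factor, uniformly in $\sigma$.

**Remark 4.2.** Off-diagonal perturbations were used in [4, 5], with amplitudes small enough that the diagonal blocks need not change. The extreme problem calls for larger amplitudes. Positivity then forces a low-rank term into a diagonal block, and this term may have eigenvalues far above those of $\sigma$. Controlling it under adaptive measurements is the main step in (a).

We bound each step of the experiment through the posterior mean of the perturbation, an idea found in [1, 4]. The posterior mean is estimated by integration by parts, as in the van Trees inequality, together with an information bound of Gill–Massar type [7]. Measurements in random bases, used in (b), appear in [3, 5].

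**Remark 4.3.** By Lemma 5.4 below, (3.2) is equivalent, within a factor $20$, to a convex problem in $O(\log^2d)$ variables. We do not obtain sharp constants in either theorem.

### 4.3. Application to polynomially decaying spectra

**Theorem 4.3.** *Let $\alpha>0$, $\lambda_k\asymp k^{-1-\alpha}$ for $k\le d$, and $d\ge n^2$. As $n\to\infty$, the rates $r_n^c$ and $r_n^s$ have the orders given in the first five rows of Table 1.*

**Remark 4.4.** For $\alpha=1$, the functional $(\operatorname{tr}\sqrt\sigma)^2$ predicts the collective rate $n^{-1/2}\log n$ under either truncation in (1.2). The true rate is $n^{-1/2}(\log n)^{3/4}$. Hence this functional does not describe the problem up to constants.

### 4.4. Application to exponentially decaying spectra

This case covers a thermal state of an oscillator, cut off at level $d$.

**Theorem 4.4.** *Let $\beta>0$, $\lambda_k\asymp e^{-\beta k}$ for $k\le d$, and $d\ge n^2$. As $n\to\infty$, we have $r_n^c\asymp n^{-1/2}$ and $r_n^s\asymp n^{-1/2}(\log n)^{1/4}$.*

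Theorems 4.3 and 4.4 are proved in Section 5.6.

## 5. Detailed proofs

### 5.1. Notation and auxiliary lemmas

Fix $\delta$ and write $\Delta=\rho-\sigma$. Until Section 5.6, $C$ denotes absolute constants.

Let $B_j=\{2^j,\dots,2^{j+1}-1\}$ for $j\ge0$. Set $I_0=I_1=\{1\}$. For $j\ge2$, let $I_j$ and $L_j$ be the first and second halves of $B_{j-1}$. Then $\lambda_i\ge\lambda_{2^j}$ for $i$ in $I_j$ or $L_j$.

Both (3.1) and (3.2) satisfy

$$r_n\ge n^{-1/2},\qquad r_n\le\sqrt{n'/n}\;r_{n'}\quad(n\le n'). \tag{5.1}$$

For (3.1) this is immediate. For (3.2), take $\eta_{ii}^2=\lambda_i/n$ for the first inequality and rescale the array for the second.

It therefore suffices, in the upper bounds, to detect at radius $C_\delta r_n$ with $Mn$ copies, where $M$ depends only on $\delta$. (If fewer than $M$ copies are available, the alternative is empty for large $C_\delta$.) By the next lemma it suffices, in the lower bounds, to treat $r\le c_\delta(r_n-Cn^{-1/2})$.

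**Lemma 5.1.** *If $r\le\delta/\sqrt n$, then $\gamma_n^c(r)\ge1-\delta$.*

*Proof.* Let $S$ exchange $e_{2i-1}$ and $e_{2i}$ for each $i$, fixing $e_d$ if $d$ is odd. Then $h=\operatorname{tr}\sigma S\in[0,1/3]$. With $t=\delta/\sqrt n$, put $\rho=(I+tS)\sigma(I+tS)/(1+2th+t^2)$. Then

$$\|\Delta\|_1\ge\operatorname{tr}\Delta S=\frac{2t(1-h^2)}{1+2th+t^2}\ge t.$$

Applying $I+tS$ to a purification of $\sigma$ and normalizing gives a purification of $\rho$. The squared overlap of the two is $(1+th)^2/(1+2th+t^2)\ge1-t^2$. Hence $\frac12\|\rho^{\otimes n}-\sigma^{\otimes n}\|_1\le\sqrt{nt^2}=\delta$. ∎

Let $(F_a)$ be a finite family of Hermitian matrices. On $2n$ copies, let $\bar F_a$ and $\bar F_a'$ be the averages of $F_a-\operatorname{tr}(\sigma F_a)I$ over the first and the last $n$ copies. Define

$$T=\sum_a\bar F_a\bar F_a',\quad f_a=\operatorname{tr}\Delta F_a,\quad Q=\sum_af_a^2,\quad G=\sum_af_aF_a,\quad\Omega=\sum_aF_a\otimes F_a.$$

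**Lemma 5.2.** *Let $\tau>0$ and $s=\tau+\sqrt{\tau Q}$. Suppose that, for all states $\rho$ considered,*

$$\operatorname{tr}\rho G^2\le CnsQ,\qquad\operatorname{tr}\rho^{\otimes2}\Omega^2\le Cn^2s^2. \tag{5.2}$$

*For $H\ge1$, measure $T$ and reject if the result exceeds $H\tau$. The type I error probability is at most $C/H^2$. The type II error probability is at most $C/\sqrt H$ whenever $Q\ge2H\tau$.*

*Proof.* Put $F_a^0=F_a-\operatorname{tr}(\rho F_a)I$, $G^0=\sum f_aF_a^0$ and $\Omega^0=\sum F_a^0\otimes F_a^0$. With subscripts indicating the copies acted on,

$$T-Q=\frac1n\sum_{b\le2n}G^0_b+\frac1{n^2}\sum_{b\le n<b'}\Omega^0_{bb'}.$$

The summands are centered. They are orthogonal for $(X,Y)\mapsto\operatorname{tr}\rho^{\otimes2n}X^*Y$, since for any two of them there is a copy on which only one acts. Centering a tensor factor is an orthogonal projection. Thus

$$\operatorname{Var}T\le\frac2n\operatorname{tr}\rho G^2+\frac1{n^2}\operatorname{tr}\rho^{\otimes2}\Omega^2\le C(sQ+s^2).$$

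Under $H_0$, $Q=0$ and $s=\tau$. If $Q\ge2H\tau$, then $s\le2Q/\sqrt H$. Chebyshev's inequality completes the proof. ∎

The diagonal case, with $F_a=\sqrt{\omega_a}\,e_ae_a^*$, is a weighted $\chi^2$-test of a classical distribution $p$ against $q$. Here $Q=\sum\omega_a(q_a-p_a)^2$. The left sides of (5.2) are at most $\|\omega q\|_2Q$ and $\|\omega q\|_2^2$, where $\omega q=(\omega_aq_a)$. By the triangle inequality, (5.2) holds if

$$\|\omega p\|_2\le n\tau,\qquad\max_a\omega_a\le n^2\tau. \tag{5.3}$$

The next lemma is a simple version of the Hellinger-process bounds of [10]. We write $h^2(p,q)=\sum_a(\sqrt{p_a}-\sqrt{q_a})^2$.

**Lemma 5.3.** *Let $\mathbb P$ and $\mathbb P_0$ be equivalent laws of a finite sequence of finitely valued observations. Let $h_t$ be the Hellinger distance between their conditional laws at step $t$. If $\mathbb E_{\mathbb P}\sum_th_t^2\le\epsilon\le1$, then $\mathrm{TV}(\mathbb P,\mathbb P_0)\le3\epsilon^{1/3}$.*

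*Proof.* Put $b=\epsilon^{2/3}$, and note that $h_t$ is determined before step $t$. Let $\mathbb P'$ use the transitions of $\mathbb P_0$ as long as $\sum_{a\le t}h_a^2\le b$, and those of $\mathbb P$ afterwards.

Along every path, the product of the one-step Hellinger affinities of $\mathbb P$ and $\mathbb P'$ is at least $1-b/2$. By backward induction, so is the affinity of the two laws. Hence $\mathrm{TV}(\mathbb P,\mathbb P')\le\sqrt b$. Also,

$$\mathrm{TV}(\mathbb P',\mathbb P_0)\le\mathbb P'\Big(\sum_th_t^2>b\Big)\le\epsilon/b+\sqrt b.$$

Adding the two bounds gives the claim. ∎

### 5.2. Proof of Theorem 4.1

Put $t_j=R_{2^j}$ and $A_J=\sum_{j=0}^J(2^jt_j)^{2/3}$. Let $J\ge0$ be the smallest index with $t_{J+1}\le A_J^{3/4}/\sqrt n$. Write $A=A_J$ and $\varrho=A^{3/4}/\sqrt n$. Since $t_0=1$ and $1\le A_{j-1}\le A_j\le3A_{j-1}$, the choice of $J$ gives

$$t_{J+1}\le\varrho\le3t_J,\qquad t_J\ge n^{-1/2}. \tag{5.4}$$

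The summands in (3.1) are nonincreasing. Their sum is therefore at most $A$ for $K=2^{J+1}-1$, and at least $A/2$ for $K\ge2^J$. For $K<2^J$ we have $R_{K+1}\ge t_J$. It follows that $\varrho/3\le r_n^c\le2\varrho$.

**Lower bound.** Let $p_k=t_k-t_{k+1}$, so that $p_k\le2^k\lambda_{2^k}$, and set

$$g_k=\frac\varrho A\sum_{j\le k\wedge J}2^{2j/3}t_j^{-1/3}.$$

This sum is at most three times its last term. Using (5.4), and $\sum_{k\ge J}4^{-k}p_k^2\le4^{-J}t_J^2$, we obtain

$$\sum_kg_kp_k=\varrho,\qquad g_k\le\frac{3\varrho}{t_J}\le9,\qquad\sum_k4^{-k}p_k^2g_k^4\le\frac{81\varrho^4}{A^3}=\frac{81}{n^2}. \tag{5.5}$$

The last inequality also gives $g_0p_0+g_1p_1\le8/\sqrt n$.

Let $0<\kappa\le1/9$. For $k\ge2$ with $p_k>0$, put $b_k=\kappa2^{-k}g_kp_k\le\lambda_{2^k}$, and take independent Haar unitaries $U_k:\mathbb C^{L_k}\to\mathbb C^{I_k}$. Then $\rho=\sigma+\sum_kb_k(U_k+U_k^*)$ is a state, and

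$$\|\Delta\|_1=\sum_{k\ge2}2^{k-1}b_k\ge\frac\kappa2\Big(\varrho-\frac8{\sqrt n}\Big).$$

We restrict to the support of $\sigma$. For a state $\Sigma$, Hölder's inequality gives $\|X\|_1\le\|\Sigma^{-1/4}X\Sigma^{-1/4}\|_2$. Take $\Sigma=\sigma^{\otimes n}$, and let $\rho'=\sigma+\Delta'$ be an independent copy of $\rho$. Then

$$\|\mathbb E\rho^{\otimes n}-\sigma^{\otimes n}\|_1^2\le\mathbb E(1+Z)^n-1\le\mathbb Ee^{nZ}-1,\qquad Z=\operatorname{tr}\sigma^{-1/2}\Delta\sigma^{-1/2}\Delta'.$$

The second inequality uses $1+Z=\operatorname{tr}\sigma^{-1/2}\rho\sigma^{-1/2}\rho'\ge0$.

Given $\Delta'$, we have $Z=\sum_k2b_k^2\operatorname{Re}\operatorname{tr}U_kM_k$ with fixed matrices $M_k$ satisfying $\|M_k\|\le1/\lambda_{2^k}$. The logarithmic Sobolev inequality on the unitary group [11] implies that, for a Haar unitary $U$ of order $N$ and any fixed $M$,

$$\mathbb E\exp(\operatorname{Re}\operatorname{tr}UM)\le\exp(C\|M\|_2^2/N).$$

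By (5.5), therefore, $\mathbb Ee^{nZ}\le\exp(Cn^2\sum_kb_k^4/\lambda_{2^k}^2)\le e^{C\kappa^4}$. Taking $\kappa$ small in terms of $\delta$ proves (a).

**Upper bound.** Let $\Pi_j$ be the projection onto the span of $\{e_i:i\ge2^j\}$. Set $\tau=\sqrt A/n$ and $c_j=2^{j/3}t_j^{-2/3}$ for $j\le J$. Then

$$\sum_{i\le j}c_i\le5c_j,\qquad\sum_{j\le J}c_j^2t_j^2=\sum_{j\le J}\frac{2^j}{c_j}=A,\qquad c_J\le\frac{\sqrt A}{t_J}\le n^2\tau. \tag{5.6}$$

For each $j\le J$, include in the family $(F_a)$ the matrix $\sqrt{c_j}\,\Pi_j$, and $\sqrt{c_j}$ times an orthonormal basis of the Hermitian operators on the range of $\Pi_j$. With $\mathbb S$ the swap operator,

$$Q=\sum_jc_jq_j^2,\qquad q_j^2=\|\Pi_j\Delta\Pi_j\|_2^2+(\operatorname{tr}\Pi_j\Delta)^2,\qquad\Omega=(I+\mathbb S)\sum_jc_j\Pi_j\otimes\Pi_j.$$

We check (5.2). By (5.6),

$$\Gamma^2:=\sum_{i,j}c_ic_j(\operatorname{tr}\rho\Pi_{i\vee j})^2\le10\sum_jc_j^2(\operatorname{tr}\rho\Pi_j)^2\le10\big(\sqrt A+\sqrt{c_JQ}\big)^2\le10n^2s^2.$$

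The two factors of $\Omega$ commute, so $\operatorname{tr}\rho^{\otimes2}\Omega^2\le4\Gamma^2$.

Next, $G=G_1+G_2$, where $G_1=\sum c_j\Pi_j\Delta\Pi_j$ and $G_2=\sum c_j\operatorname{tr}(\Pi_j\Delta)\Pi_j$. The Cauchy–Schwarz inequality gives $\operatorname{tr}\rho G_2^2\le\Gamma Q$.

Let $D=\sum c_j\Pi_j$, with diagonal entries $D_i$. Then $(G_1)_{il}=(D_i\wedge D_l)\Delta_{il}$ and $\sum_{i,l}(D_i\wedge D_l)|\Delta_{il}|^2\le Q$. Consequently $\|D^{-1/2}G_1\|_2^2\le Q$, and

$$\|D^{1/2}\rho D^{1/2}\|\le\max_iD_i\lambda_i+\|D^{1/2}\Delta D^{1/2}\|_2\le5\sqrt A+\sqrt{5c_JQ}\le5ns.$$

Multiplying these bounds gives $\operatorname{tr}\rho G_1^2\le5nsQ$. Thus (5.2) holds.

Finally, $\Pi_j\Delta\Pi_j-\Pi_{j+1}\Delta\Pi_{j+1}$ has rank at most $2^{j+1}$ and Hilbert–Schmidt norm at most $q_j$. By positivity of $\rho$ and $\sigma$,

$$\|\Pi_{J+1}\Delta\Pi_{J+1}\|_1\le2t_{J+1}+|\operatorname{tr}\Pi_{J+1}\Delta|\le2t_{J+1}+(1+2^{J/2})q_J.$$

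Summing over $j$ gives

$$\|\Delta\|_1\le2t_{J+1}+4\sum_{j\le J}2^{j/2}q_j\le2\varrho+4\sqrt{AQ}.$$

Since $A\tau=\varrho^2$, the condition $\|\Delta\|_1\ge(2+4\sqrt{2H})\varrho$ forces $Q\ge2H\tau$. Lemma 5.2, with $H$ large, proves (b). ∎

### 5.3. A dyadic form of the extreme problem

Put $m_j=2^j\lambda_{2^j}$, so that $m_j\le1\le\sum_km_k$. Let

$$V=\max\sum_j\Big(m_j\sum_{k\ge j}\mu_{jk}\Big)^{1/2}, \tag{5.7}$$

where the maximum is over nonnegative arrays $(\mu_{jk})_{0\le j\le k}$ such that

$$\sum_{j\le k}\mu_{jk}\le m_k\ \text{ for all }k,\qquad n^2\sum_k2^{-k}\max_{j\le k}(2^{-j}\mu_{jk})^2\le1. \tag{5.8}$$

**Lemma 5.4.** *We have $r_n^s\le V\le20r_n^s$. Moreover, there is an array $\eta$ satisfying (3.3), whose nonzero rows and nonzero columns have disjoint index sets, such that*

$$\sum_i\sqrt{\lambda_i}\,s_i\ge\frac{V-4n^{-1/2}}{16},\qquad\sum_{i:s_i>0}\frac{\eta_{il}^2}{s_i^2}\le2\ \text{ for all }l, \tag{5.9}$$

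*where $s_i^2=\sum_l\eta_{il}^2$.*

*Proof.* Given $\eta$ satisfying (3.3), let $\mu_{jk}$ be the sum of $\eta_{il}^2$ over $i\in B_j$, $l\in B_k$. By the Cauchy–Schwarz inequality, $\mu$ satisfies (5.8) and the objective does not decrease. So $r_n^s\le V$.

Conversely, take an extreme array $\mu$ and delete the columns $k=0,1$. As $\mu_{jk}\le2^{j+k/2}/n$, this costs at most $4n^{-1/2}$. Then delete whichever of the rows $j=0,1$ contributes less. At least half of the remaining value survives.

Set $\eta_{il}^2=2^{-j-k}\mu_{jk}$ for $i\in I_j$, $l\in L_k$ and the remaining pairs $(j,k)$, and set the other entries to zero. Since $2^{j-2}\le|I_j|\le2^j$ and $|L_k|=2^{k-2}$, the constraints (3.3) hold, and

$$\sum_{i\in I_j}\sqrt{\lambda_i}\,s_i\ge\frac18\Big(m_j\sum_k\mu_{jk}\Big)^{1/2}.$$

For $l\in L_k$ we have $\eta_{il}^2/s_i^2\le1/|L_k|$, and column $l$ has at most $2|L_k|$ nonzero entries. This proves (5.9). Together with (5.1), it also gives $V\le20r_n^s$. ∎

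### 5.4. Proof of Theorem 4.2(a)

**The prior.** Multiply the array of Lemma 5.4 by $\sqrt\kappa$, where $0<\kappa\le1/2$, keeping the notation $\eta_{il}$ and $s_i$. Below, $i$ runs over nonzero rows and $l,l'$ over nonzero columns. With $\nu_l=\max_i\eta_{il}^2$,

$$\sum_i\eta_{il}^2\le\lambda_l/2,\qquad\sum_l\nu_l^2\le\kappa^2/n^2.$$

Let $z_{il}=e^{\mathrm i\phi_{il}}$ be independent uniform phases, and put

$$\psi_i=\sqrt{\lambda_i/2}\,e_i+\sum_l\eta_{il}z_{il}e_l,\qquad\rho=\sigma+\sum_i(\psi_i\psi_i^*-\mathbb E\psi_i\psi_i^*).$$

The matrices $\rho$ and $\sigma$ have the same diagonal, and

$$\rho\succeq\frac\sigma2+\sum_i\psi_i\psi_i^*. \tag{5.10}$$

Thus $\rho$ is a state with the same support as $\sigma$. We compress all measurements to this support.

**Separation.** The row–column block of $\Delta$ is $\operatorname{diag}(\theta)O$, where $\theta_i=\sqrt{\lambda_i/2}\,s_i$ and $O_{il}=\eta_{il}\bar z_{il}/s_i$. The matrix $\Gamma=OO^*$ has unit diagonal. By (5.9),

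$$\mathbb E(\Gamma^2)_{ii}=1+\sum_{i'\ne i}\sum_l|O_{il}|^2|O_{i'l}|^2\le3.$$

Pairing the block with the polar factor of $O$, and then using Hölder's inequality for the spectral measure of $\Gamma$ at $e_i$, gives

$$\|\Delta\|_1\ge\sum_i\theta_i(\Gamma^{1/2})_{ii}\ge\sum_i\theta_i\big((\Gamma^2)_{ii}\big)^{-1/2}.$$

By Markov's inequality, the $\theta$-weighted mean of $(\Gamma^2)_{ii}$ is at most $6/\delta$ with probability at least $1-\delta/2$. On this event, Jensen's inequality yields

$$\|\Delta\|_1\ge\sqrt{\delta/6}\sum_i\theta_i\ge\frac{\sqrt{\delta\kappa}}{56}\,(V-4n^{-1/2}). \tag{5.11}$$

**The scores.** To bound the Bayes risk from below, we may fix the random seed and refine every measurement into rank-one elements. At each step the past then determines a finite family of nonzero vectors $v$ with $\sum_vvv^*=I$.

Fix $t<n$. Let $Y=(v_1,\dots,v_t)$ be the outcomes so far, and $\mathcal L=\prod_{a\le t}q_a$ their likelihood, where $q_a=\langle v_a,\rho v_a\rangle$. Expectations now refer to the joint law of the phases and the outcomes. Write $\partial_{il}=\partial/\partial\phi_{il}$, write $v(l)$ for the coordinates of $v$, and set

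$$\xi_{il,a}=\eta_{il}z_{il}\,\frac{\partial_{il}q_a}{q_a},\qquad\xi_{il}=\sum_{a\le t}\xi_{il,a}.$$

Since $\operatorname{tr}\rho=1$ identically, the $\xi_{il,a}$ are martingale differences given the phases. Also, $|\partial_{il}\langle v,\rho v\rangle|\le2\eta_{il}|v(l)||\langle v,\psi_i\rangle|$. By (5.10),

$$\sum_v\sum_i\frac{(\partial_{il}\langle v,\rho v\rangle)^2}{\langle v,\rho v\rangle}\le4\nu_l\sum_v|v(l)|^2=4\nu_l.$$

Hence

$$\sum_{i,l}\mathbb E|\xi_{il}|^2=\sum_{a\le t}\sum_{i,l}\mathbb E|\xi_{il,a}|^2\le4n\sum_l\nu_l^2\le\frac{4\kappa^2}n. \tag{5.12}$$

**The posterior mean.** We shall write

$$\mathbb E[\Delta\mid Y]=X_1+X_1^*+X_2+X_3,$$

where $X_1$ is the row–column block and $X_2+X_3$ is the column–column block. Integration by parts in $\phi_{il}$ gives $\mathbb E[\eta_{il}z_{il}\mid Y]=\mathrm i\,\mathbb E[\xi_{il}\mid Y]$. Therefore, by (5.12),

$$\mathbb E\|\sigma^{-1/2}X_1\|_2^2\le2\kappa^2/n. \tag{5.13}$$

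For $l\ne l'$, let $\mathcal D_{ll'}=\sum_i\eta_{il}\eta_{il'}z_{il}\bar z_{il'}\,\partial_{il}\partial_{il'}$. Two integrations by parts give $\mathbb E[\Delta_{ll'}\mid Y]=\mathbb E[\mathcal D_{ll'}\mathcal L/\mathcal L\mid Y]$. By the product rule,

$$\frac{\mathcal D_{ll'}\mathcal L}{\mathcal L}=\sum_{a\le t}\frac{\mathcal D_{ll'}q_a}{q_a}+\sum_i\Big(\xi_{il}\bar\xi_{il'}-\sum_{a\le t}\xi_{il,a}\bar\xi_{il',a}\Big).$$

Let $X_2$ and $X_3$ be the conditional expectations of the two sums on the right, each with zero diagonal. We bound them in different norms.

The first sum is again a martingale given the phases, and

$$|\mathcal D_{ll'}\langle v,\rho v\rangle|\le2|v(l)||v(l')|\sum_i\eta_{il}^2\eta_{il'}^2\le\lambda_l\nu_{l'}|v(l)||v(l')|.$$

Using $\sum_l\lambda_l|v(l)|^2\le2\langle v,\rho v\rangle$, we get

$$\sum_v\sum_{l\ne l'}\frac{|\mathcal D_{ll'}\langle v,\rho v\rangle|^2}{\lambda_l\langle v,\rho v\rangle}\le2\sum_{l'}\nu_{l'}^2,\qquad\text{so}\qquad\mathbb E\|\sigma^{-1/2}X_2\|_2^2\le\frac{2\kappa^2}n. \tag{5.14}$$

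The second sum is the off-diagonal part of a difference of two positive matrices. The expected trace of each is given by (5.12). Removing the diagonal at most doubles the trace norm, so

$$\mathbb E\|X_3\|_1\le16\kappa^2/n. \tag{5.15}$$

**Indistinguishability.** Given $Y$, the next outcome has probabilities $p_v=\langle v,\sigma v\rangle$ under $H_0$. Under the mixture, it has probabilities $p_v+a_v+b_v$, where

$$a_v=\operatorname{Re}\langle v,(2X_1+X_2)v\rangle,\qquad b_v=\langle v,X_3v\rangle.$$

We have $(\sqrt{p+a+b}-\sqrt p)^2\le\min\{(a+b)^2/p,\,|a+b|\}\le4a^2/p+2|b|$. Moreover, $|\langle v,Xv\rangle|^2\le p_v\|\sigma^{-1/2}Xv\|^2$ for any matrix $X$. Summing over $v$ and applying (5.13)–(5.15) gives

$$\mathbb Eh_{t+1}^2\le4\,\mathbb E\|\sigma^{-1/2}(2X_1+X_2)\|_2^2+2\,\mathbb E\|X_3\|_1\le112\kappa^2/n.$$

By Lemma 5.3, the total variation distance between the null and mixture laws of all outcomes is at most $3(112\kappa^2)^{1/3}$. Choose $\kappa$ so that this is at most $\delta/2$. Together with (5.11), this proves (a). ∎

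### 5.5. Proof of Theorem 4.2(b)

By padding with zero eigenvalues, we may assume $d=2^{N+1}-1$. We may also assume $\sigma\succ0$. Indeed, apply the channel $\rho\mapsto(1-t)\rho+tI/d$ to every copy. This multiplies distances by $1-t$, and $V$ is upper semicontinuous in the spectrum by compactness, so a small $t$ costs only a constant factor.

Finally, we may assume $V<1/2$, since otherwise the alternative is empty for large $C_\delta$. Let $P_j$ be the projection onto $\mathbb C^{B_j}$, and put $\Delta_{jk}=P_j\Delta P_k$.

**Lemma 5.5.** *There are an index $K\ge0$, numbers $x_0\ge\dots\ge x_N\ge1$ with $x_k=1$ for $k>K$, and numbers $0\le y_k\le3nV$ with $y_k=0$ for $k\le K$, having the following property. If*

$$w_{jk}=(x_j-y_k)_+\quad(j\le k\wedge K),\qquad W_k=\sum_{j\le k\wedge K}2^jw_{jk},$$

*then*

$$\sum_km_k\Big(\frac1{x_k}+y_k\Big)\le4V,\qquad\sum_k2^kW_k^2\le72n^2V^2,\qquad W_k\le6n^2V\lambda_{2^k}. \tag{5.16}$$

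*Proof.* Let $\mu^*$ attain (5.7). Its row sums are positive, because the square root has infinite slope at zero. Put $\hat x_j=(m_j/\sum_k\mu^*_{jk})^{1/2}$, so that $\sum m_j/\hat x_j=V$.

By first-order optimality, the maximum of $\sum\hat x_j\mu_{jk}$ under (5.8) is also $V$. Lagrange duality for the linear constraints in (5.8), which are strictly feasible, gives

$$V=\min_{\hat y\ge0}\Big\{\sum_km_k\hat y_k+\frac{\mathcal W}n\Big\},\qquad\mathcal W^2=\sum_k2^k\hat W_k^2,\qquad\hat W_k=\sum_{j\le k}2^j(\hat x_j-\hat y_k)_+.$$

Fix a minimizer $\hat y$. Then $\mathcal W\le nV$. If $\hat W_k>0$, increasing $\hat y_k$ decreases $\hat W_k$ at rate at least one. Minimality therefore gives $m_k\ge2^k\hat W_k/(n\mathcal W)$, and so $\hat W_k\le n^2V\lambda_{2^k}$ for all $k$.

If $\hat x_k\le\max(1,2\hat y_k)$, then $1\le1/\hat x_k+\hat y_k$. The sum of $m_k$ over such $k$ is thus at most $2V<1$. Hence there is a largest $K$ with $\hat x_K>\max(1,2\hat y_K)$, and $\sum_{k>K}m_k\le2V$. Since $2^K\hat y_K\le\hat W_K$,

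$$\sum_{j\le K}2^j\hat x_j\le\hat W_K+2^{K+1}\hat y_K\le3\hat W_K.$$

Set $x_j=\max_{j\le i\le K}\hat x_i$ for $j\le K$, and $y_k=\hat y_k\wedge x_0$ for $k>K$. Then $x_0\le3\hat W_K\le3nV$.

For any nonnegative sequence $f$, we have $\sum_{j\le K}2^j\max_{j\le i\le K}f_i\le2\sum_{i\le K}2^if_i$. It follows that $W_k\le6\hat W_K$ for $k\le K$, and $W_k\le2\hat W_k$ for $k>K$. These bounds imply (5.16). ∎

For $j\le k\wedge K$, put $\pi_{jk}=2^jw_{jk}/W_k$, interpreted as zero if $W_k=0$. Define

$$N_{jk}=\lfloor2^k\pi_{jk}\rfloor+1,\qquad\Lambda_j=\sum_{k\ge j}\lambda_{2^k}\lceil2^{-j}N_{jk}\rceil\ge\lambda_{2^j}.$$

Then $\sum_jN_{jk}\le2^{k+1}$ and $\lceil2^{-j}N_{jk}\rceil\le2^{k-j}\pi_{jk}+1$. As $x$ is nonincreasing,

$$\sum_{j\le K}\frac{2^j\Lambda_j}{x_j}\le3\sum_k\frac{m_k}{x_k}\le12V. \tag{5.17}$$

The test will control the two functionals

$$\mathcal F(\rho)=\sum_k\Big(\frac1{x_k}+y_k\Big)\operatorname{tr}P_k\rho,\qquad\mathcal Q(\rho)=\sum_{j\le K}\sum_{k\ge j}\frac{w_{jk}}{\Lambda_j}\|\Delta_{jk}\|_2^2.$$

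Note that $\mathcal F(\sigma)\le4V$.

**Lemma 5.6.** *For every state $\rho$, we have $\|\Delta\|_1\le2\mathcal F(\rho)+4V+7\sqrt{V\mathcal Q(\rho)}$.*

*Proof.* Let $\Pi=\sum_{k>K}P_k$. Since $\sigma$ is diagonal,

$$\Delta=\Pi\Delta\Pi+S+S^*+\sum_{j\le K}(S_j+S_j^*),$$

where

$$S=\sum_{j\le K<k}\frac{x_j\wedge y_k}{x_j}P_j\rho P_k,\qquad S_j=\frac12\Delta_{jj}+\sum_{k>j}\frac{w_{jk}}{x_j}\Delta_{jk}.$$

By positivity, $\|\Pi\Delta\Pi\|_1\le\mathcal F(\rho)+\mathcal F(\sigma)$.

Next, $S=\int_0^\infty D_t\rho D_t'\,dt$, with $D_t=\sum_{j\le K}x_j^{-1}\mathbf 1_{\{t<x_j\}}P_j$ and $D_t'=\sum_{k>K}\mathbf 1_{\{t<y_k\}}P_k$. Integrating the inequality $2\|D_t\rho D_t'\|_1\le\operatorname{tr}\rho D_t^2+\operatorname{tr}\rho D_t'^2$ gives $2\|S\|_1\le\mathcal F(\rho)$.

Finally, $S_j$ has rank at most $2^j$, and $w_{jk}\le x_j$. Hence

$$\|S_j\|_1^2\le\frac{2^j}{x_j}\sum_{k\ge j}w_{jk}\|\Delta_{jk}\|_2^2.$$

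By (5.17) and the Cauchy–Schwarz inequality, $\sum_j\|S_j\|_1\le\sqrt{12V\mathcal Q(\rho)}$. ∎

**The linear statistic.** Measure $n$ copies with $(P_k)$, and let $\hat{\mathcal F}$ be the average of $1/x_k+y_k$ over the outcomes. These values are at most $1+3nV\le4nV$. So $\hat{\mathcal F}$ has mean $\mathcal F(\rho)$ and variance at most $4V\mathcal F(\rho)$.

The event $\hat{\mathcal F}>HV$ therefore has probability at most $4/H$ under $H_0$. It has probability at least $1-8/H$ if $\mathcal F(\rho)\ge2HV$.

**The random measurement.** For each $j\le k\wedge K$, list $N_{jk}$ pairs $(i,l)\in B_j\times B_k$, allowing repetitions. Within each list, let $i$ cycle through $B_j$. Across all lists with the same $k$, let $l$ cycle through $B_k$. Then each $i$ occurs at most $\lceil2^{-j}N_{jk}\rceil$ times as a first index in list $(j,k)$, and each $l$ occurs at most twice in total as a second index.

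Let $U$ and $U'$ be independent block-diagonal unitaries, Haar distributed on each $\mathbb C^{B_j}$. To each pair $a=(i,l)$ in list $(j,k)$ attach the vectors

$$v_{a,\pm}=\sqrt{\lambda_{2^k}/\Lambda_j}\;Ue_i\pm U'e_l.$$

The cross terms cancel on summing over the sign, so $\sum v_{a,\pm}v_{a,\pm}^*\preceq2I+4I$. The matrices $v_{a,\pm}v_{a,\pm}^*/6$, together with one remainder, thus form a measurement.

Let $p$ and $q$ be its outcome distributions under $\sigma$ and $\rho$. Give the outcomes $(a,\pm)$ the weight $\omega=W_k/\lambda_{2^k}$, and give the remainder weight zero. Since $\Lambda_j\ge\lambda_{2^j}$, we have $p_{a,\pm}\le\frac23\lambda_{2^k}$. By (5.16), condition (5.3) holds with $\tau=12V$, for every $U$ and $U'$.

Let $X_a=\operatorname{Re}\langle Ue_i,\Delta U'e_l\rangle$. Then

$$(q-p)_{a,+}-(q-p)_{a,-}=\frac23\sqrt{\lambda_{2^k}/\Lambda_j}\,X_a.$$

The quantity $Q=\sum\omega(q-p)^2$ consequently satisfies

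$$Q\ge Z:=\frac29\sum_a\frac{W_k}{\Lambda_j}X_a^2.$$

We have $\mathbb EX_a^2=2^{-j-k-1}\|\Delta_{jk}\|_2^2$ and $N_{jk}W_k\ge2^{j+k}w_{jk}$. Hence $\mathbb EZ\ge\mathcal Q(\rho)/9$.

A uniform complex unit vector $u$ satisfies $\mathbb E\|Mu\|^4\le2(\mathbb E\|Mu\|^2)^2$ for every matrix $M$. Apply this to $Ue_i$ and then to $U'e_l$, and average over the uniform phase of $\langle Ue_i,\Delta U'e_l\rangle$. This gives $\mathbb EX_a^4\le6(\mathbb EX_a^2)^2$. By Minkowski's inequality, $\mathbb EZ^2\le6(\mathbb EZ)^2$. The Paley–Zygmund inequality now yields

$$\mathbb P\big(Q\ge\mathcal Q(\rho)/18\big)\ge1/24. \tag{5.18}$$

**The test.** Draw $M$ such measurements independently. Apply each to $2n$ fresh copies, and run the classical test of Lemma 5.2 on its outcomes. Reject if one of these tests rejects or if $\hat{\mathcal F}>HV$. This procedure is nonadaptive and uses $(2M+1)n$ copies.

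The type I error probability is at most $4/H+CM/H^2$. By Lemma 5.6, if $\|\Delta\|_1\ge(4H+4+7\sqrt{432H})V$, then $\mathcal F(\rho)\ge2HV$ or $\mathcal Q(\rho)\ge432HV=36H\tau$.

In the first case, the type II error probability is at most $8/H$. In the second, it is at most $(23/24)^M+C/\sqrt H$, by (5.18) and Lemma 5.2. Choose $M$, and then $H$, large in terms of $\delta$. Since $V\le20r_n^s$, this proves (b). ∎

### 5.6. Proofs of Theorems 4.3 and 4.4

Constants may now depend on $\alpha$, $\beta$ and the constants in the assumptions on $\lambda_k$.

**Collective measurements.** In the polynomial case, $R_k\lesssim k^{-\alpha}$ for all $k$, and $R_k\asymp k^{-\alpha}$ for $k\le d/2$. The first term in (3.1) decreases with $K$ and the second increases.

- For $\alpha<1$, they are of orders $K^{-\alpha}$ and $n^{-1/2}K^{(1-\alpha)/2}$, which balance at $K\asymp n^{1/(1+\alpha)}$.
- For $\alpha=1$, they are of orders $K^{-1}$ and $n^{-1/2}(\log2K)^{3/4}$, so the minimum is of order $n^{-1/2}(\log n)^{3/4}$.
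- For $\alpha>1$, and in the exponential case, the sum in (3.1) is bounded, so the rate is $n^{-1/2}$.

**Single-copy measurements.** By Lemma 5.4 it is enough to evaluate $V$. Every array satisfying (5.8) obeys

$$\mu_{jk}\le\min\{m_k,\ u_k2^{j+k/2}/n\}\quad\text{for some }u_k\ge0\text{ with }\sum_ku_k^2\le1. \tag{5.19}$$

Conversely, arrays with one nonzero entry show that

$$V^2\ge m_j\min\{m_k,\ 2^{j+k/2}/n\}\quad\text{for all }j\le k. \tag{5.20}$$

In the polynomial case $m_j\asymp2^{-\alpha j}$ for $2^j\le d$, and (5.19) gives

$$\sum_{k\ge j}\mu_{jk}\lesssim\min\big\{2^{-\alpha j},\ (2^j/n)^{2\alpha/(2\alpha+1)}\big\}.$$

For $\alpha<1/2$, the resulting bounds on the terms of (5.7) increase geometrically up to $2^j\asymp n^{2/(2\alpha+3)}$ and then decrease geometrically. Thus $V\lesssim n^{-2\alpha/(2\alpha+3)}$. The matching lower bound is (5.20), with this $j$ and $k=j$.

For $\alpha>1/2$, the bounds decrease geometrically from $j=0$, so $V\lesssim n^{-\alpha/(2\alpha+1)}$. The matching lower bound is (5.20), with $j=0$ and $2^k\asymp n^{2/(2\alpha+1)}$.

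For $\alpha=1/2$, (5.19) gives $m_j\mu_{jk}\lesssim\min\{2^{-(j+k)/2},u_k2^{(j+k)/2}/n\}$. Summing first over $j$, and then using Hölder's inequality for $k\le\log_2n$, we obtain

$$V\le\sum_{k}\sum_{j\le k}\sqrt{m_j\mu_{jk}}\lesssim\sum_k\min\{(u_k/n)^{1/4},2^{-k/4}\}\lesssim n^{-1/4}(\log n)^{7/8},$$

where $\mu$ is an extreme array. For the reverse inequality, take an integer $b$ with $2^b\asymp n\sqrt{\log n}$. Put $\mu_{j,b-j}=c\,2^{-(b-j)/2}$ for $0\le j\le b/2$, and set the other entries to zero. For small $c$ this array satisfies (5.8), and its value is of order $b2^{-b/4}\asymp n^{-1/4}(\log n)^{7/8}$.

In the exponential case, splitting the sum at $2^k\asymp(2/\beta)\log n$ in (5.19) gives $\sum_k\mu_{jk}\lesssim2^j\sqrt{\log n}/n$. Since $\sum_j\sqrt{2^jm_j}$ is bounded, $V\lesssim n^{-1/2}(\log n)^{1/4}$. The matching lower bound is (5.20), with $j=0$ and $2^k$ the largest power of two not exceeding $(\log n)/(2\beta)$. ∎
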